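\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\XX}{\mathbb X}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\bz}{\boldsymbol\zeta}
\newcommand{\bp}{\boldsymbol\psi}
\newcommand{\be}{\boldsymbol\eta}
\newcommand{\bw}{\mathbf w}
\newcommand{\bk}{\mathbf k}
\newcommand{\bG}{\mathbf G}
\newcommand{\bA}{\mathbf A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
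\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}

\begin{document}

\title[Return to equilibrium for the floating body problem]{Global solutions and return to equilibrium for the nonlinear floating body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the full two-dimensional gravity water waves equations in infinite depth, in the presence of a partially immersed object which is either fixed or free to move vertically. The object has vertical sides near the waterline and is otherwise arbitrary. We prove that if the linearized equations, that is, F. John's problem, have no trapped mode, then small, smooth and localized data generate global solutions. The waves decay like $t^{-1/2}$ and scatter with a logarithmic phase correction, and the object returns to its equilibrium position at the rate $t^{-1+\delta}$. The absence of trapped modes is necessary for these estimates. It holds whenever the object lies below its waterline segment, for instance for every rectangular barge. The proof shows that the object breaks the cubic structure of deep water waves only through terms controlled by the velocity field in its vicinity, and that these terms are integrable in time.
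\end{abstract}

\maketitle

\section{Introduction}

\subsection{General setting}

A floating object that is pushed down and released oscillates, radiates waves, and comes back to rest. This experiment, known as the decay test, is used to calibrate models of ships and of wave energy converters. In a perfect fluid nothing is dissipated, and the object can stop only because the waves carry its energy to infinity. The mathematical study of this mechanism has so far relied on simplified models.

The first of them is the linear model of F. John \cite{John}, for which Ursell \cite{Ursell} studied the decay of the free motion. Its Cauchy problem was solved in the energy space by Lannes and Ming \cite{LM} for fixed objects, and by Lannes and Paulsen \cite{LP} for freely floating ones. The latter paper also shows that vertical motions can be $C^\infty$, whereas horizontal ones have limited regularity. In infinite depth, a limiting absorption principle is given in \cite{HL}, and Maity, Ocqueteau and Tucsnak \cite{MOT} recently proved algebraic decay of the local energy near a fixed object. A second family of models, proposed in \cite{L17}, keeps nonlinear effects but replaces the Euler equations by shallow water approximations. The return to equilibrium is investigated in that framework in \cite{Bocchi,BL}.

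For the Euler equations themselves, the available results with contact points are local in time; see \cite{ABZ} for vertical walls, \cite{Poyferre} for a priori estimates with an emerging bottom, and \cite{MW} with surface tension. Without solid boundaries, Wu \cite{Wu} proved almost global existence of small two-dimensional waves. Global existence and modified scattering were obtained by Ionescu and Pusateri \cite{IP} and Alazard and Delort \cite{AD}, and by another method by Ifrim and Tataru \cite{IT}. Su, Su and Wang \cite{SSW} have added a pair of point vortices that retreat from the surface. A floating object raises a different difficulty. It does not go away, it modifies the linear part of the equations by an amount which is not small, and it destroys the translation and scaling invariances on which these proofs rely. This is the situation considered here.

\subsection{Statement of the problem}

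The gravity and the density of the fluid are equal to $1$.

\begin{assumption}\label{ass}
At equilibrium the object is a compact set $\cB\subset\R^2$ such that $\cB\cap\{z\ge-5\}=[-\ell,\ell]\times[-5,5]$ for some $\ell>0$, and $\Omega_0=\{z<0\}\setminus\cB$ is a connected Lipschitz domain. Its mass is given by Archimedes' law, $\mathfrak m=|\cB\cap\{z<0\}|$.
\end{assumption}

The number $5$ only fixes the unit of length; the object need not be small or symmetric. At time $t$ it occupies $\cB+q(t)e_z$. The free surface $\Gamma$ is the graph of $\zeta(t,\cdot)$ over $\cE=\{|x|>\ell\}$. We denote by $\Omega$ the fluid domain, by $\Gamma^{\rm w}$ the wetted boundary, and by ${\rm n}$ the normal pointing out of the fluid. The equations for the velocity potential $\phi$ are
\begin{equation}\label{E1}
\begin{cases}
\Delta\phi=0\ \text{ in }\Omega,\qquad \nabla\phi\in L^2(\Omega),\qquad \partial_{\rm n}\phi=\dot q\,{\rm n}_z\ \text{ on }\Gamma^{\rm w},\\
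\zeta_t=\phi_z-\zeta_x\phi_x,\qquad \phi_t+\frac12|\nabla\phi|^2+\zeta=0\ \text{ on }\Gamma.
\end{cases}
\end{equation}
Either the object is \emph{fixed}, $q\equiv0$, or it is \emph{heaving} according to Newton's law,
\begin{equation}\label{E2}
\mathfrak m\ddot q+2\ell q=-\int_{\Gamma^{\rm w}}\big(\phi_t+\tfrac12|\nabla\phi|^2\big){\rm n}_z .
\end{equation}
The contact points slide freely along the walls. F. John's problem is the linearization of this system at rest, and a trapped mode is a time harmonic solution of it with finite energy.

\subsection{Presentation of the results}

A simplified statement of Theorem \ref{main} and Corollary \ref{cor} is the following.

\begin{theorem*}
If there is no trapped mode, then every smooth and localized initial state of small size $\ep$, compatible with the vertical walls, generates a global smooth solution. The waves decay like $\ep t^{-1/2}$ and scatter with a logarithmic phase correction, and $|q|+|\dot q|\lesssim\ep t^{-1+\delta}$. These estimates fail if there is a trapped mode. There is no trapped mode if $\cB\subset\{|x|\le\ell\}$.
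\end{theorem*}

To our knowledge, this is the first global existence result, and the first proof of return to equilibrium, for a floating object governed by the full Euler equations. Finite depth, inclined walls, sway and roll are not covered, and we do not claim that the rate for $q$ is optimal. The proof answers two questions.

\subsubsection{The cubic structure in the presence of an object}
Since the waves decay only like $t^{-1/2}$, the growth rate in the energy estimates must be quadratic in their amplitude $\cA$.

\medbreak\noindent{\bf Question 1.} Does this property of deep water waves survive the presence of the object?\medbreak

We obtain the growth rate $\cA^2+\cL$, where $\cL$ measures the velocity near and below the object. For the high derivatives, we reflect each half of the surface across its wall, as in \cite{ABZ}, and use Wu's unknown \cite{Wu}. The object then appears as an analytic forcing term. For the scaling vector field, we dilate from the contact points, in the spirit of the weighted derivative $\rho\dx$ of \cite{LM}, and estimate the linearized equations with a modified energy, as in \cite{HIT}. The correction has to be built across the object, from both halves of the surface, because mass passes under the hull.

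\subsubsection{Decay near the object}
The quantity $\cL$ is linear in the solution.

\medbreak\noindent{\bf Question 2.} Why is $\cL$ integrable in time?\medbreak

The scaling vector field $S$ bounds the local velocity by $t^{-1}$ times \emph{compact} functionals of the solution $U$ and of $SU$. On time intervals of length $t^{1/4}$, $SU$ is close to a solution of F. John's problem, so that these functionals gain a small power of $t$ on average. This uses only the absence of eigenvalues; no resolvent estimate is needed.

\subsection{Organization of the paper}

Section \ref{S2} contains the elliptic estimates, the local theory and the discussion of trapped modes. Question 1 is answered in Section \ref{S3} and Question 2 in Section \ref{S4}. The outgoing waves are described in Section \ref{S5}, and the main result is stated and proved in Section \ref{S6}.

\subsection{Notations}

Constants may depend on the object. We write $\jb x=(1+|x|^2)^{1/2}$ and $|\cdot|_p$ for the $L^p$ norm, and we identify $X=(x,z)$ with $x+iz$. The Fourier transform is $\hat f(\xi)=\int e^{-ix\xi}f$, the Hilbert transform $H$ has symbol $-i\sgn\xi$, $|D|=H\dx$, and $P_\pm=\frac12(1\pm iH)$. We write $f^\sharp(x,y)=\frac{f(x)-f(y)}{x-y}$ and $df=f'(y)\,dy$.

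A function $f$ on $\cE$ is identified with the two even functions $f^\pm(x)=f(\pm(\ell+|x|))$. \emph{Unless otherwise stated, surface quantities are computed from these even extensions}, so that $|x|$ is the distance to the wall. We omit the sign $\pm$, and norms are summed over both sides. Bold letters denote triples $\mathbf f=(f^+,f^-,f_{\rm b})$ with $f_{\rm b}\in\R$, and
\[
\jb{\mathbf f,\mathbf g}=\int_\cE fg+2\ell f_{\rm b}g_{\rm b}.
\]
A triple is in $H^s$ if $f^\pm\in H^s(\R)$. A function on $\cE$, such as $x\dx f$, is regarded as a triple with $f_{\rm b}=0$. For a fixed object, the third components and their equations are deleted. Finally, $\varsigma$ is an even test function on $(-1,1)$ with integral $1$, and $\varsigma_\rho=\rho^{-1}\varsigma(\cdot/\rho)$. Used on both sides, it satisfies $\jb{\varsigma_\rho,1}=1$.

\section{The Dirichlet-Neumann operator and the local theory}\label{S2}

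We write the problem as an evolution equation in \S\ref{S21} and describe its Dirichlet-Neumann operator in \S\ref{S22}. Local solutions are constructed in \S\ref{S23}, and trapped modes are discussed in \S\ref{S24}. Throughout, $|\zeta|_{W^{1,\infty}}+|q|$ is small.

\subsection{Reformulation and functional spaces}\label{S21}

Let $\{\phi\}=\frac1{2\ell}\int_{\Gamma^{\rm w}}\phi\,{\rm n}_z$, so that $\{1\}=1$. The unknown is $U=(\bz,\bp)$, with
\[
\bz=(\zeta^+,\zeta^-,q),\qquad \bp=(\psi^+,\psi^-,\psi_{\rm b}),\qquad \psi=\phi_{|\Gamma},\qquad \psi_{\rm b}=\{\phi\}+\frac{\mathfrak m\dot q}{2\ell}.
\]
Let $\mu=4\ell^2/\mathfrak m$ for a heaving object and $\mu=0$ for a fixed one. The symmetric operator $\bG=\bG[\bz]$ is defined by
\[
\jb{\bG\bp,\bp}=\min\Big\{\int_\Omega|\nabla\phi|^2+\mu(\psi_{\rm b}-\{\phi\})^2\ :\ \phi_{|\Gamma}=\psi\Big\}.
\]
We call the minimizer the potential of $\bp$. It solves the first line of \eqref{E1} with $\dot q=(\bG\bp)_{\rm b}$, and the surface component of $\bG\bp$ is $G\bp=(\phi_z-\zeta_x\phi_x)_{|\Gamma}$.

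Let $\bG_0=\bG[0]$ and $|\bp|_*^2=\jb{\bG_0\bp,\bp}$. We denote by $\dot H^{1/2}$ the Hilbert space of triples with $|\bp|_*<\infty$, modulo the constants $(c,c,c)$. It is the analogue in infinite depth of the trace space of \cite{LM}. With $\psi_0=\int\varsigma\psi^+$ and $\rho\ge2$, one has
\begin{equation}\label{spaces}
\big||D|^{1/2}\psi\big|_2\lesssim|\bp|_*\lesssim|\bp|_{H^{1/2}},\qquad |\bp-\psi_0|_{L^2(|x|\le\rho)}\lesssim\rho^{1/2}\log\rho\,|\bp|_* .
\end{equation}
For the first inequality, restrict $\phi$ to a thin sector at each contact point and reflect. For the second, use an extension supported near the surface. The third follows from the first, which bounds $\psi^\pm$ in BMO, and from Poincar\'e's inequality on a bounded part of $\Omega_0$. Truncation and a logarithmic cutoff show that $H^\infty$ is dense in $\dot H^{1/2}$. We set
\[
\XX=L^2\times\dot H^{1/2},\qquad u=\zeta+i|D|^{1/2}\psi,\qquad |U|_{\XX^s}=|U|_\XX+|u|_{H^s},\qquad \XX^\infty=\bigcap_s\XX^s .
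\]

Choose $R$ with $\cB\subset(-R+2,R-2)^2$, and let
\[
\cO=\{|x|<R,\ -R<z<-3\},\qquad K=\{X\in\overline{\Omega_0}\setminus\cO:\ z\le-2,\ |x|\le R+|z|\}.
\]
The set $K$ separates the fluid into $\Omega\cap\cO$ and two outer components, one on each side. We define
\[
[\phi]_\alpha=\sup_{X\in K}\jb X^\alpha|\nabla\phi(X)|,\qquad 0\le\alpha\le1 .
\]
A map $(x,z)\mapsto(x,z+\chi_1(z)\zeta(x)+q\chi_2(x,z))$, with suitable cutoffs, sends $\Omega_0$ onto $\Omega$ and is the identity near $K$. In these coordinates the potential depends analytically on $(\zeta,q)\in W^{1,\infty}\times\R$, in the Dirichlet norm. Each $X\in K$ is the center of a disk of radius $\sim\jb X$ in which $\phi$ is harmonic, after reflection in the walls. Hence, if $\phi^0$ is the potential for $\bz=0$,
\begin{equation}\label{deep}
[\phi]_1\lesssim|\bp|_*,\qquad [\phi-\phi^0]_1\lesssim(|\zeta|_{W^{1,\infty}}+|q|)|\bp|_* .
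\end{equation}

Let $\chi_\cO$ be a cutoff with bounded support, equal to $1$ on $\cO$ and to $0$ on the outer components. Green's formula gives
\begin{equation}\label{flux}
2\ell(\bG\bp)_{\rm b}=\int_K\nabla\phi\cdot\nabla\chi_\cO=O([\phi]_0).
\end{equation}
The field $\mathsf F=\phi_z\nabla\phi-\frac12|\nabla\phi|^2e_z$ is divergence free, and $2\ell\frac d{dt}\{\phi\}=\int_{\Gamma^{\rm w}}(\phi_t+\dot q\phi_z){\rm n}_z$. Thus \eqref{E2} reads $2\ell(\dot\psi_{\rm b}+q)=\int_{\Gamma^{\rm w}}\mathsf F\cdot{\rm n}$; for a Lipschitz hull these integrals make sense by \cite{JK}. The problem is therefore equivalent to
\begin{equation}\label{sys}
\dt\bz=\bG\bp,\qquad \dt\psi+\zeta=-\frac{\psi_x^2}2+\frac{(G\bp+\zeta_x\psi_x)^2}{2(1+\zeta_x^2)},\qquad \dt\psi_{\rm b}+q=\mathcal Q(\phi),
\end{equation}
where $\mathcal Q(\phi)=\frac1{2\ell}\int_K\mathsf F\cdot\nabla\chi_\cO$. As in \cite{LM}, a solution modulo constants is realized by setting the Bernoulli constant to zero. The energy $\mathcal H=\frac12\jb{\bz,\bz}+\frac12\jb{\bG\bp,\bp}\sim|U|_\XX^2$ is conserved.

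\subsection{A Cauchy integral formula}\label{S22}

On each side, let $Z=x+i\zeta$ and let $v=V+iB$ be the velocity at the surface. Then
\[
h:=\psi_x-iG\bp=\bar vZ_x .
\]
The Cauchy integral on the reflected surface is
\[
\fH f=\frac1{\pi i}\,{\rm p.v.}\!\int\frac{f(y)Z_y(y)}{Z(x)-Z(y)}\,dy=-iHf+\fK f,\qquad \fK f=\frac1{\pi i}\int\log(1+i\zeta^\sharp)\,df .
\]
Take a cutoff $\chi$ equal to $1$ on the outer component under consideration. We require it to vanish on $\cO$ and on the other side of the vertical line through the wall, with $|\nabla\chi|\lesssim\jb X^{-1}$. Extend $\chi$ and $\phi$ evenly across this line. Then $F=\phi_x-i\phi_z$ is holomorphic where $\chi\ne0$, and the Cauchy--Pompeiu formula for $\chi F\in L^2$ gives
\begin{equation}\label{cauchy}
(1-\fH)\bar v=e(Z),\qquad e(Z)=\frac2\pi\iint\frac{F\,\bar\partial\chi(X)}{Z-X}\,dX .
\end{equation}
The area integral is over part of $K$ and its mirror image, where $|Z-X|\gtrsim\jb x+|X|$ if $|\im Z|\le1$. Thus $e$ is holomorphic in this strip, and
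\begin{equation}\label{ebound}
|e^{(k)}(Z)|\lesssim[\phi]_\alpha\jb x^{-\alpha-k},\qquad 0<\alpha<1,\quad k\ge0 .
\end{equation}
Multiplying \eqref{cauchy} by $Z_x$, we get
\begin{equation}\label{heq}
(1+iH)h=\cK h+Z_xe(Z),\qquad \cK h=\frac1{\pi i}\dx\int\log(1+i\zeta^\sharp)h(y)\,dy ,
\end{equation}
whose imaginary part is $G\bp=|D|\psi-\im(\cK h+Z_xe(Z))$. Let $\cK_n$ be the part of $\cK$ of degree $n$ in $\zeta$.

\begin{lemma}\label{LG}
For all integers $j\ge0$,
\begin{gather}
|\cK_nh|_{H^j}\le C_jn^{j+2}(C|\zeta|_{W^{1,\infty}})^{n-1}|\zeta|_{W^{j+3,\infty}}|h|_{H^{-1}},\label{Kn}\\
|\jb x^{-1}\cK h|_2\lesssim|\zeta|_{W^{2,\infty}}\big(|\jb x^{-1}h|_2+|\jb x^{-1}Hh|_2\big),\label{Kw}\\
\big|\bG\bp-|D|\psi\big|_{H^j}\le C_j(1+|\zeta|_{W^{j+3,\infty}})|\bp|_*,\label{Gsm}\\
|(\bG-\bG_0)\bp|_{H^1}\lesssim(|\zeta|_{W^{4,\infty}}+|q|)|\bp|_* .\label{GG0}
\end{gather}
\end{lemma}

\begin{proof}
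A derivative of order $k$ of $\zeta^\sharp$ is $O(\jb{x-y}^{-1}|\zeta|_{W^{k+1,\infty}})$. For $n\ge2$, the kernel of $\cK_n$ and its derivatives are thus $O(\jb{x-y}^{-2})$, and \eqref{Kn} follows by interpolation between the norms of $\zeta$. For $n=1$, the only other terms are of the form $\zeta^{(k)}(x)(x-y)^{-1}1_{|x-y|>1}$, and truncated Hilbert transforms are bounded on $L^2$.

In the same way, $\cK$ is the sum of $\zeta_xH$, of $-\zeta_x$ times the Hilbert transform truncated to $|x-y|<1$, and of an operator with kernel $O(|\zeta|_{W^{2,\infty}}\jb{x-y}^{-2})$. The last two are bounded on $\jb xL^2$, because $\jb x^{-1}\jb{x-y}^{-2}\jb y\lesssim\jb{x-y}^{-2}+\jb x^{-1}\jb y^{-1}$. This gives \eqref{Kw}.

Finally, $|h|_{H^{-1}}\lesssim|\bp|_*$ by \eqref{spaces}. The last two estimates follow from \eqref{heq}, \eqref{Kn}, \eqref{deep}, \eqref{flux}, and \eqref{ebound} with $\alpha=2/3$, applied to $\phi$ and to $\phi-\phi^0$.
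\end{proof}

By \eqref{Gsm}, $\bG_0$ is a nonnegative self-adjoint operator on $L^2$, and $\bG_0^s$ has domain $H^s$ for $s\ge0$. F. John's problem is
\[
\dt U+\bA U=0,\qquad \bA=\begin{pmatrix}0&-\bG_0\\1&0\end{pmatrix}.
\]
The map $U\mapsto\bz+i\bG_0^{1/2}\bp$ identifies $\XX$ with the complex space $L^2$, and $\bA$ with $i\bG_0^{1/2}$.

\subsection{Linearization and local well-posedness}\label{S23}

Let $D_t=\dt+V\dx$ and $a=1+D_tB$. For a variation $(\be,\dot\bp)$ of $U$, we use the good unknown $W=(\be,\bw)$ with $\bw=\dot\bp-B\eta$. At fixed $q$, the variation of $\phi$ is the potential of $\bw$. As in \cite{L05}, the variation of $\bG\bp$ is then $\bG\bw-\dx(V\eta)$. The linearized equations are
\begin{equation}\label{lin}
\dt\be+\dx(V\eta)-\bG\bw=\mathbf f,\qquad D_tw+a\eta=0,\qquad \dt w_{\rm b}+\eta_{\rm b}=f_* ,
\end{equation}
where $\mathbf f=\eta_{\rm b}\,\partial_q\bG\bp$ and $f_*$ is the variation of $\mathcal Q(\phi)$. The second equation is equivalent to $D_t\dot\psi+\eta=BD_t\eta$. It is obtained by varying Bernoulli's equation with $\zeta_t$ in place of $G\bp$, so it is unaffected by variations of the object.

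If $U$ is a solution, then $U_\lambda=(\lambda^{-1}\bz,\lambda^{-3/2}\bp)(\lambda^{1/2}t,\lambda x)$ solves the problem for the object $\cB/\lambda$, whose operator we denote by $\bG_\lambda$. Its derivative at $\lambda=1$ is
\[
SU=\big(S_0\bz-\bz,\ S_0\bp-\tfrac32\bp\big),\qquad S_0=\tfrac t2\dt+x\dx .
\]

\begin{lemma}\label{Lvar}
If $|\zeta|_{W^{4,\infty}}\le1$, then $|\partial_q\bG\bp|_2+|\partial_\lambda\bG_\lambda\bp|_2\lesssim[\phi]_{1/4}$ at $\lambda=1$.
\end{lemma}

\begin{proof}
Map the fluid domain onto the one with parameters $(\lambda,q')$ by a horizontal translation on each outer component and a similarity on $\cO$. These maps can be glued in $K$ with a differential $I+O((|\lambda-1|+|q'-q|)\jb X^{-1})$. This changes the Dirichlet integral only in $K$, and changes neither $\mu$ nor $\{\cdot\}$. The derivative $\dot\phi$ of the transported potential therefore satisfies
\[
\|\nabla\dot\phi\|_{L^2(\Omega)}\lesssim\|\jb X^{-1}\nabla\phi\|_{L^2(K)}\lesssim[\phi]_{1/4}.
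\]
It is harmonic in the reflected strips $\{z>-2\}$ and vanishes on $\Gamma$. Its normal derivative on $\Gamma$ in $L^2$, and $\{\dot\phi\}$, thus obey the same bound. The dependence of $\ell$ on $\lambda$ contributes a multiple of \eqref{flux}.
\end{proof}

\begin{proposition}\label{LWP}
There are $m\ge30$ and $\ep_*>0$ such that, if $U^{\rm in}\in\XX^\infty$ and $|U^{\rm in}|_{\XX^m}\le\ep_*$, then \eqref{sys} has a unique solution $U\in C^\infty([0,1];\XX^\infty)$ with data $U^{\rm in}$. It depends smoothly on $U^{\rm in}$. If moreover $x\dx U^{\rm in}\in\XX^\infty$, then $SU\in C^\infty([0,1];\XX^\infty)$, and its good unknown $W$ solves \eqref{lin} with sources such that
\begin{equation}\label{src}
|\mathbf f|_2+|f_*|\lesssim[\phi]_{1/4}(1+|W|_\XX).
\end{equation}
\end{proposition}

\begin{proof}
As in \cite{L05}, we use the Nash--Moser theorem \cite[II.3.1.1 and III.1.1.1]{Ham}. It states that a smooth tame map between tame Fr\'echet spaces, whose differentials near the origin have a continuous tame family of inverses, has a smooth local inverse.

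Write \eqref{sys} as $\dt U=\mathcal F(U)$, and let $\Xi(U)=(U(0),\dt U-\mathcal F(U))$ on $C^\infty([0,1];\XX^\infty)$. The spaces are tame, since $\XX^s$ is the scale of a self-adjoint operator. After reflection, the potential is harmonic near the surface in a strip without corners. The tame elliptic estimates in a strip \cite[Chapters 2 and 3]{L13} and the analytic dependence noted in \S\ref{S21} therefore show that $\mathcal F$ and $\Xi$ are smooth tame near the origin.

Inverting the differential of $\Xi$ amounts to solving \eqref{lin} with given data and additional sources, and with $a\ge1/2$. Subtracting from $\bw$ its initial value and the time integral of its source, we may assume that all data and sources lie in $H^\infty$. By \eqref{Gsm} and \eqref{deep}, the system then consists of two ordinary differential equations and two copies of
\[
\dt\eta+\dx(V\eta)-|D|w=f_1,\qquad D_tw+a\eta=f_2\qquad\text{on }\R,
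\]
coupled by terms that are bounded on $H^s\times H^{s+1/2}$ with tame bounds. The energy $\int a|\jb D^s\eta|^2+|w|^2_{H^{s+1/2}}$ and the usual commutator estimates give a unique solution with tame estimates, depending continuously on $U$. Hence $\Xi$ is invertible on a neighborhood of the origin. Any such neighborhood contains a set $\{|U^{\rm in}|_{\XX^m}\le\ep_*\}\times\{0\}$.

The difference of two smooth solutions with the same data solves the linearized system with a source that is quadratic in a higher norm. By interpolation this source is linear in the lowest norm, and Gronwall's lemma gives uniqueness.

Finally, let $\mathcal F_\lambda$ correspond to $\cB/\lambda$. It is jointly smooth in $(\lambda,U)$, by the change of variables of Lemma \ref{Lvar}, and $U_\lambda\to U$ as $\lambda\to1^-$. Hence $\Xi(U_\lambda)=(U_\lambda(0),(\mathcal F_\lambda-\mathcal F)(U_\lambda))$ is differentiable at $\lambda=1^-$, and so is $U_\lambda$. We obtain \eqref{lin}, with the $\lambda$-derivatives added to $\mathbf f$ and $f_*$. The bound \eqref{src} follows from Lemma \ref{Lvar} and its proof, \eqref{deep}, and the fact that $\mathcal Q$ is quadratic in $\nabla\phi$ on a bounded part of $K$.
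\end{proof}

Since $\dt U$ solves the linearized equations, the last statement does not depend on the origin of time. From now on, $W=(\be,\bw)$ is the good unknown of $SU$.

\subsection{Trapped modes}\label{S24}

\begin{definition}
A trapped mode is an eigenfunction of $\bG_0$ in $L^2$.
\end{definition}

The next result is due to John \cite{John} for a fixed object. For freely floating objects his argument requires a large frequency, see also \cite{Ku}. For heave, this restriction disappears if the argument is applied inside the object as well.

\begin{proposition}\label{PJ}
If $\cB\subset\{|x|\le\ell\}$, there is no trapped mode, whether the object is fixed or heaving.
\end{proposition}

\begin{proof}
We use the physical abscissa. Let $\bG_0\bp=\nu\bp$ with $\bp\neq0$ real; necessarily $\nu>0$. For $|x|>\ell$, the function $y(x)=\int_{-\infty}^0\phi_xe^{\nu z}dz$ is square integrable and solves $y''+\nu^2y=0$. Hence $y=0$.

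Extend $\nabla\phi$ by $\nu\psi_{\rm b}e_z$ in the object, and $\psi$ by $\psi_{\rm b}$ on $(-\ell,\ell)$; for a fixed object, extend both by $0$. We get a divergence free field $\mathsf v$ in $\{z<0\}$ with normal trace $\nu\psi$. By Archimedes' law, $\iint|\mathsf v|^2=\jb{\bG_0\bp,\bp}=\nu\jb{\bp,\bp}$. Test $\mathsf v$ against $\nabla(k(x)e^{\nu z})$, with $k\in C_c^\infty(\R)$ constant on $[-\ell,\ell]$. Since $y=0$, this gives $\int k\psi=\iint k\,(\mathsf v\cdot e_z)e^{\nu z}$. Letting $k\to\psi$ in $L^2$, we find $\jb{\bp,\bp}\le\frac1{2\nu}\iint|\mathsf v|^2=\frac12\jb{\bp,\bp}$, a contradiction.
\end{proof}

\section{Energy estimates}\label{S3}

After some preliminary bounds in \S\ref{S31}, we estimate the high derivatives of $U$ in \S\ref{S32} and the weighted derivative $SU$ in \S\ref{S33}. No assumption on trapped modes is needed in this section.

\subsection{Control norms and the Taylor coefficient}\label{S31}

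Along a smooth solution, let $\cD=a\dx$ and $r=a^{-1}D_ta-V_x$. The equations at the surface give
\begin{equation}\label{euler}
D_tZ=v,\qquad D_tv+i=i\cD Z,\qquad [D_t,\cD]=r\cD,\qquad (D_t^2-i\cD)v=iraZ_x .
\end{equation}
We introduce $\fb_\alpha=\sum_{j\le2}[\dt^j\phi]_\alpha$ and
\begin{gather*}
\cA=|u|_{W^{20,\infty}}+|q|+\fb_{2/3},\qquad \cL=\fb_{1/4}+\sum_{j\le1}|\jb x^{-2}\dt^jh|_{H^7},\\
\cN=|U|_\XX+|\zeta|_{H^{N+1/2}}+|v|_{H^N}.
\end{gather*}
We enlarge $m$, once and for all, so that for small $|U|_{\XX^m}$
\begin{equation}\label{low}
\cA+\cL+|(v,D_tv,r)|_{H^{20}}\lesssim|U|_{\XX^m}.
\end{equation}
In this section, $N\ge m$ is an integer and $|U|_{\XX^m}$ is small depending on $N$. Since $\psi_x=V+B\zeta_x$, we have $|U|_{\XX^N}\lesssim\cN$. By \eqref{ebound}, each function $\tilde e=(\dt^je^{(k)})(Z)$ with $j\le2$ satisfies, for $1\le s\le N$,
\begin{equation}\label{eS}
|\tilde e|_{H^s}\lesssim\cA(1+|\zeta|_{H^s}),\qquad |\tilde e|_\infty+|\dx\tilde e|_{H^{s-1}}\lesssim\cL(1+|\zeta|_{H^s}).
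\end{equation}

\begin{lemma}\label{LT}
Let $n\ge1$ and $\mathsf T=\int f_1^\sharp\cdots f_n^\sharp\,df_{n+1}$. For $s\ge0$,
\[
|\mathsf T|_{H^s}\le C_sn^{s+2}C^n\sum_j|f_j|_{H^s}\prod_{k\ne j}|f_k|_{W^{2,\infty}} .
\]
If $s$ is an integer, then $|\mathsf T|_{H^s}\le C_s^n|f_j|_{H^s}\prod_{k\ne j}|f_k|_{W^{s+2,\infty}}$ for each $j$.
\end{lemma}

\begin{proof}
We first prove the second bound for $s=0$. If $j=n+1$, integrate by parts; the resulting kernel is treated as in \eqref{Kn}. If $j=1$, write $\mathsf T=\int f_1^\sharp\,b(x,y)dy$, where $b$ is Lipschitz. On $|x-y|<1$, replacing $b$ by $b(x,x)$ leaves a truncated Hilbert transform and a bounded kernel. On $|x-y|>1$, the kernel is integrable if $n\ge2$. If $n=1$, we get a truncated Hilbert transform of $f_1f_2'$, and $f_1(x)\int_{|x-y|>1}(x-y)^{-1}df_2=O(|f_1(x)||f_2|_\infty)$. Leibniz' rule gives the case of integer $s$.

For the first bound, decompose $\mathsf T$ telescopically according to the factor $f_j$ carrying the highest dyadic frequency $2^k$. Each term is estimated in $L^2$ as above, and has spectrum in $|\xi|\lesssim n2^k$. The terms can therefore be summed in $H^s$ for $s>0$.
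\end{proof}

The lemma applies to all the integrals below, after expansion in powers of $\zeta^\sharp$. We use Wu's commutator identities \cite{Wu}. Since $\fH$ is invariant under reparametrization, $[Y,\fH]f=\frac1{\pi i}\int\frac{(YZ)^\sharp}{Z^\sharp}df$ for $Y=D_t$, $\cD$ or $Z_x^{-1}\dx$. With \eqref{euler} and \eqref{cauchy}, this yields
\begin{gather}
[D_t^2\pm i\cD,\fH]f=\frac1{\pi i}\int\Big((1\pm1)\frac{(D_tv)^\sharp}{Z^\sharp}-\Big(\frac{v^\sharp}{Z^\sharp}\Big)^2\Big)df+\frac2{\pi i}\int\frac{v^\sharp}{Z^\sharp}\,dD_tf,\label{comm}\\
(1-\fH)D_t\bar v=D_t(e(Z))+\frac1{\pi i}\int\frac{v^\sharp}{Z^\sharp}\,d\bar v .\label{acc}
\end{gather}

\begin{lemma}\label{Lr}
One has $|(v,D_tv,a-1)|_{W^{8,\infty}}\lesssim\cA$ and $|(D_tv,a-1)|_{H^{N-1/2}}\lesssim\cN$. Moreover,
\[
|r|_{H^{N-1/2}}\lesssim\cA(1+\cN),\qquad |r|_{W^{5,\infty}}\lesssim\cA^2+\cL .
\]
\end{lemma}

\begin{proof}
The bound on $v$ follows from \eqref{heq}, \eqref{Kn} and \eqref{eS}. Since $D_t\bar v=-a\zeta_x-i(a-1)$, the imaginary part of \eqref{acc} is
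\[
a-1=-|D|\zeta-H((a-1)\zeta_x)-\im\Big(\fK D_t\bar v+D_t(e(Z))+\frac1{\pi i}\int\frac{v^\sharp}{Z^\sharp}d\bar v\Big).
\]
By Lemma \ref{LT}, \eqref{low} and \eqref{eS}, all the terms on the right but the first are $O(\cA)$ in $H^9$. In $H^{N-1/2}$, the right-hand side is $O(\cN+\cA|a-1|_{H^{N-1/2}})$. This proves the bounds on $a$ and $D_tv$.

Next, apply $D_t^2+i\cD$ to \eqref{cauchy}. By \eqref{euler} and \eqref{comm},
\begin{equation}\label{req}
(1-\fH)(ra\bar Z_x)=i(D_t^2+i\cD)(e(Z))+\frac2\pi\int\frac{(D_tv)^\sharp d\bar v+v^\sharp dD_t\bar v}{Z^\sharp}-\frac1\pi\int\Big(\frac{v^\sharp}{Z^\sharp}\Big)^2d\bar v .
\end{equation}
The real part of the left-hand side is $ra+H(ra\zeta_x)-\re\fK(ra\bar Z_x)$. Its last two terms are $O(\cA|ra|_{H^6})$ in $H^6$, and $O(\cA|ra|_{H^{N-1/2}}+\cN|ra|_{H^6})$ in $H^{N-1/2}$. The right-hand side is $O(\cA)$ in $H^6$ and $O(\cA(1+\cN))$ in $H^{N-1/2}$. Hence $|ra|_{H^6}\lesssim\cA$, and the first bound on $r$ follows.

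For the last bound, the term containing $e$ is $O(\cL)$ in $W^{5,\infty}$. The two terms just discussed, and the parts of the integrals of degree at least three, are $O(\cA^2)$ in $H^6$. After an integration by parts, the real part of the quadratic term is $\frac2\pi\int\re((D_tv)^\sharp\bar v^\sharp)\,dy$. This integral converges absolutely and is $O(\cA^2)$ in $W^{5,\infty}$.
\end{proof}

\subsection{Higher order estimates}\label{S32}

\begin{proposition}\label{PN}
There is a functional $E_N\sim\cN^2$ such that $\frac d{dt}E_N\lesssim(\cA^2+\cL)(\cN+\cN^2)$.
\end{proposition}

\begin{proof}
{\bf Step 1.} The equation for Wu's unknown $\theta=(1-\fH)(Z-\bar Z)$. By \eqref{euler}, $(D_t^2-i\cD)(Z-\bar Z)=-2D_t\bar v$. Hence \eqref{comm} and \eqref{acc} give
\[
(D_t^2-i\cD)\theta=-2D_t(e(Z))-\frac2{\pi i}\int\frac{v^\sharp}{Z^\sharp}dv+\frac2\pi\int\Big(\frac{v^\sharp}{Z^\sharp}\Big)^2d\zeta .
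\]
Formula \eqref{cauchy} also holds for $\bar v^2$, with a function $e_2$ obtained by replacing $F$ by $F^2$. Since $Z_x^{-1}\dx$ commutes with $\fH$, we get
\[
\frac1{\pi i}\int\frac{\bar v^\sharp}{Z^\sharp}d\bar v=[\bar v,\fH]\frac{\bar v_x}{Z_x}=\tfrac12e_2'(Z)-\bar ve'(Z)=:e_3 .
\]
Using the conjugate of this identity, we find
\[
(D_t^2-i\cD)\theta=\mathcal G:=\frac4\pi\int\frac{v^\sharp\zeta^\sharp}{|Z^\sharp|^2}dv+\frac2\pi\int\Big(\frac{v^\sharp}{Z^\sharp}\Big)^2d\zeta-2D_t(e(Z))+2\bar e_3 .
\]
Both integrals are cubic. By Lemma \ref{LT} and \eqref{eS}, which also holds for $e_2$,
\begin{equation}\label{Gb}
|\dx\mathcal G|_\infty\lesssim\cA^2+\cL,\qquad |\dx\mathcal G|_{H^{N-1}}\lesssim(\cA^2+\cL)(1+\cN).
\end{equation}

\noindent{\bf Step 2.} The energy. Let $\theta_0=\cD^N\theta$, $\theta_1=\cD^ND_t\theta$ and, summing over both sides,
\[
E_N=\int_\R\frac{|\theta_1|^2}a+\re\int_\R(-i\dx\theta_0)\bar\theta_0+\mathcal H .
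\]
We use Moser's inequality: for $s=0$ or $1/2$, a product of functions $f_j$ carrying $N-1$ derivatives in total is bounded in $H^s$ by $C\sum_j|f_j|_{H^{N-1+s}}\prod_{k\ne j}|f_k|_\infty$. We have
\[
\theta=4iP_+\zeta-2i\fK\zeta,\qquad D_t\theta=4iP_+B-2i\fK B-\frac2\pi\int\frac{v^\sharp}{Z^\sharp}d\zeta .
\]
Lemmas \ref{LT} and \ref{Lr} then give $|\dx\theta|_\infty+|\dx D_t\theta|_\infty\lesssim\cA$ and $|\theta|_{H^{N+1/2}}+|D_t\theta|_{H^N}\lesssim\cN$, as well as
\[
\theta_0=4iP_+\dx^N\zeta+O_{H^{1/2}}(\cA\cN),\qquad \theta_1=4iP_+\dx^NB+O_{L^2}(\cA\cN).
\]
The real part of \eqref{cauchy} gives $\dx^NV=-H\dx^NB+O_{L^2}(\cA\cN+|U|_\XX)$. Since $|v|_2\lesssim|U|_{\XX^{1/2}}$, the lower order norms are controlled by interpolation. Hence $E_N\sim\cN^2$.

\noindent{\bf Step 3.} Its derivative. Let $R_0=[D_t,\cD^N]\theta$ and $R_1=[D_t,\cD^N]D_t\theta$. Then $D_t\theta_0=\theta_1+R_0$ and $D_t\theta_1=i\cD\theta_0+\cD^N\mathcal G+R_1$, so that
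\[
\frac d{dt}E_N=-\int\frac ra|\theta_1|^2+2\re\int\frac{(\cD^N\mathcal G+R_1)\bar\theta_1}a+2\re\int(-i\dx\theta_0)\bar R_0 .
\]
Now $[D_t,\cD^N]=\sum_{j<N}\binom N{j+1}(\cD^jr)\cD^{N-j}$. Moser's inequality, Lemma \ref{Lr} and \eqref{Gb} therefore give
\[
|R_0|_{H^{1/2}}+|R_1|_2+|\cD^N\mathcal G|_2\lesssim(\cA^2+\cL)(1+\cN),
\]
and the result follows.
\end{proof}

\subsection{The weighted estimate}\label{S33}

By \eqref{lin}, \eqref{src} and \eqref{GG0},
\begin{equation}\label{Wlin}
|\dt W+\bA W|_{H^{-1}\times H^{-1/2}}\lesssim\cA|W|_\XX+[\phi]_{1/4}.
\end{equation}
We also need the inequality
\begin{equation}\label{hankel}
\Big|\int_\R b\,P_-f\,P_-g\Big|\lesssim|b|_{W^{5,\infty}}|f|_{H^{-2}}|g|_{H^{-2}} .
\end{equation}
It holds because inhomogeneous dyadic blocks of $P_-f$ and $P_-g$, of frequencies $2^j$ and $2^k$, interact only with the frequencies of $b$ such that $\jb\xi\sim2^{\max(j,k)}$.

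\begin{proposition}\label{PW}
There is a functional $E_S\sim|W|^2_\XX$ such that $\frac d{dt}E_S\lesssim(\cA^2+\cL)(|W|_\XX+|W|_\XX^2)$.
\end{proposition}

\begin{proof}
We write $|W|=|W|_\XX$, and $\simeq$ for equality up to $O((\cA^2+\cL)(|W|+|W|^2))$.

\noindent{\bf Step 1.} The natural energy. Let $E=\int_\cE a\eta^2+2\ell\eta_{\rm b}^2+\jb{\bG\bw,\bw}$ and $h_w=w_x-iG\bw$. The variation formula for $\bG$, with Lemma \ref{Lvar}'s change of variables for the dependence on $q$, gives
\[
\jb{(\dt\bG)\bw,\bw}=\int_\cE\zeta_t\re(h_w^2/Z_x)+O(|\dot q||W|^2),
\]
and $|\dot q|\lesssim\cL$ by \eqref{flux}. Also, $-2Vw_xG\bw=\re(-iVh_w^2)$ and $\zeta_t-iVZ_x=-iv$. Hence \eqref{lin}, \eqref{src} and Lemma \ref{Lr} yield
\[
\frac{dE}{dt}\simeq\int_\cE ra\eta^2+\im\int_\cE\frac v{Z_x}h_w^2\simeq\im\int_\cE\frac v{Z_x}h_w^2 .
\]
The function $\im(vh_w^2/Z_x)$ is invariant under the reflections. By \eqref{Gsm}, $h_w=2P_-w_x+O_{H^1}(|W|)$ on each side, so \eqref{hankel} gives $|\int bh_w^2|\lesssim|b|_{W^{5,\infty}}|W|^2$. We may thus replace $Z_x$ by $1$ and cut off $v$ near the object.

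For the rest of the proof we use the \emph{physical} abscissa, and $P_\pm$ act on the physical line. Let $\beta_0(x)$ be smooth, equal to $0$ for $|x|\le2R+2$ and to $1$ for $|x|\ge2R+3$. Let $b_0=\beta_0v$ and $b_1=\beta_0D_tv$. We have shown that
\begin{equation}\label{dE}
\frac{dE}{dt}\simeq\im\int_\R b_0h_w^2 .
\end{equation}
By \eqref{euler} and Lemma \ref{Lr},
\begin{equation}\label{beq}
|\dt b_0-b_1|_{W^{5,\infty}}+|\dt b_1-i\dx b_0|_{W^{5,\infty}}\lesssim\cA^2+\cL .
\end{equation}

\noindent{\bf Step 2.} Transfer to the whole line. We call a distribution $k$ a \emph{tail} if $|k|+|k'|\lesssim x^{-2}|W|$ for $|x|\ge2R+2$. For a tail, $|b_jk|_{H^1}\lesssim\cL|W|$. If $k=O_{L^2}(|W|)$ is supported in $|x|\le2R+1$ and has zero mean, then $P_-k$ is a tail.

Let $\beta(X)$ be smooth, equal to $0$ for $|X|\le2R$ and to $1$ for $|X|\ge2R+1$. Let $\Phi$ be the holomorphic function on $\{|X|>2R,\,z<0\}$ whose real part is the potential of $\bw-w_0$ in $\Omega_0$. We normalize it so that $\im\Phi$ has zero mean on $\{2R<|X|<2R+1,\,z<0\}$. On the surface, $\dx\Phi=w_x-iG_0\bw$. Subtracting from $\beta\Phi$ the Cauchy transform
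\[
\Phi_1(Z)=\frac1\pi\iint_{z<0}\frac{\Phi\,\bar\partial\beta(X)}{Z-X}\,dX
\]
leaves a holomorphic function of finite energy in the lower half-plane, while $\Phi_1$ is holomorphic in the upper one. Hence $P_+\dx(\beta\Phi)=\dx\Phi_1$ is a tail. Define
\[
\fh=2P_-\dx\big(\beta(w-w_0)\big),\qquad \fn=2P_-\big(\beta\eta+\jb{\be,1-\beta}\varsigma\big),
\]
where the third component of $1-\beta$ is $1$. The second term in $\fn$ restores the mass removed by the cutoff. Both functions are $O(|W|)$ in $H^{-1}$.

Modulo tails, $\fh$ is equal to $\dx(\beta\Phi)$ and to $2iP_-\dx(\beta\im\Phi)$. With \eqref{GG0}, it follows that $h_w-\fh$ is, on the support of $b_0$, the sum of a tail and of a term $O_{H^1}(\cA|W|)$. We may therefore replace $h_w$ by $\fh$ in \eqref{dE}.

Next, $\beta G_0\bw=-\dx(\beta\im\Phi)+\beta_x\im\Phi$, and Green's formula gives $\jb{\bG_0\bw,1-\beta}=-\int\beta_x\im\Phi\,dx$. Thus $\beta_x\im\Phi+\jb{\bG_0\bw,1-\beta}\varsigma$ has zero mean. Using \eqref{Wlin}, we obtain
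\begin{equation}\label{hn}
\dt\fn=i\fh,\qquad \dt\fh=-\dx\fn,
\end{equation}
modulo tails and terms with negative frequencies that are $O(\cA|W|+\cL)$ in $H^{-2}$.

\noindent{\bf Step 3.} The correction. By \eqref{beq}, \eqref{hn} and \eqref{hankel},
\begin{align*}
\frac d{dt}\int b_0\fn\fh&\simeq i\int b_0\fh^2+\int b_1\fn\fh+\frac12\int(\dx b_0)\fn^2,\\
\frac d{dt}\,\frac i2\int b_1\fn^2&\simeq-\int b_1\fn\fh-\frac12\int(\dx b_0)\fn^2 .
\end{align*}
Hence $E_S=E+\re\int(b_0\fn\fh+\frac i2b_1\fn^2)$ satisfies $\frac d{dt}E_S\simeq0$. The correction is $O(\cA|W|^2)$ by \eqref{hankel}, so $E_S\sim|W|^2$.
\end{proof}

\section{Decay near the object}\label{S4}

From now on we assume that there is no trapped mode. In \S\ref{S41} we bound the velocity on $K$ by a weak norm of $\dt\bz$. We prove the decay of this norm for F. John's problem in \S\ref{S42}, and for the nonlinear problem in \S\ref{S43}.

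For $\sigma\in\{0,1/4\}$, let $\mathbb T_\sigma$ be the Hilbert space of triples $\bk$ with $\jb x^\sigma k\in L^2$ and $\jb x^{1+\sigma}k'\in L^2$. We denote by $\|\cdot\|_\sigma$ the dual norm. Since $\frac t2\dt\bz=\be+\bz-x\zeta_x$, an integration by parts gives
\begin{equation}\label{vf}
t\|\dt\bz\|_\sigma\lesssim\|\be\|_\sigma+|\jb x^{-\sigma}\zeta|_2+|q| .
\end{equation}

\subsection{The velocity below the surface}\label{S41}

Let $Y=|\jb x^{-1}h|_2+|\jb x^{-1}Hh|_2$.

\begin{lemma}\label{LN}
One has $[\phi]_{1/2-\sigma}\lesssim\|\bG\bp\|_\sigma+|\zeta|_\infty Y$.
\end{lemma}

\begin{proof}
We use physical coordinates. Consider the exterior of the union of $(\cB+qe_z)\cap\{z\le0\}$ and of its mirror image in $\{z=0\}$. For $X\in K$, let $k$ be the potential generated in this domain by a unit dipole at $X$ and its mirror image, with homogeneous Neumann condition and vanishing at infinity. It is even in $z$, and
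\begin{equation}\label{kb}
|\nabla^jk(x,z)|\lesssim(|x|+|X|)^{-1-j}\quad(|z|\le1,\ j=0,1),\qquad |\{k\}|\lesssim|X|^{-1}.
\end{equation}
Indeed, for large $|X|$, $k$ is the sum of the two free dipoles and of the solution of an exterior Neumann problem whose data have zero mean and size $O(|X|^{-2})$. By Laurent expansion and reflection in the walls, the derivatives of order $j$ of this correction are $O(|X|^{-2}\jb x^{-1-j})$ for $|z|\le1$. For bounded $X$, one subtracts truncated dipoles instead, together with their images in the wall if $X$ is close to it.

On $\Gamma$ we have $k_z-\zeta_xk_x=-\dx\int_0^\zeta k_x\,dz$, and $k_x=0$ on the walls. By Green's formula, the derivative of $\phi$ at $X$ in the direction of the dipole is, up to its sign,
\[
\int_\cE k(x,\zeta)\,G\bp\,dx+2\ell\{k\}(\bG\bp)_{\rm b}-\int_\cE\psi_x\int_0^\zeta k_x\,dz\,dx .
\]
By \eqref{kb}, the triple $\bk=(k(\cdot,0),\{k\})$ has norm $O(|X|^{\sigma-1/2})$ in $\mathbb T_\sigma$. The above expression differs from $\jb{\bG\bp,\bk}$ by at most $C\int|\zeta||h|(|x|+|X|)^{-2}dx\lesssim|\zeta|_\infty Y|X|^{-1/2}$.
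\end{proof}

\subsection{The linear problem}\label{S42}

The map $J(\be,\bw)=\be$ is compact from $\XX$ to the dual of $\mathbb T_{1/4}$.

\begin{proposition}\label{PL}
For all $\tau\ge1$ and $W_0\in\XX$, one has $\int_0^\tau\|Je^{-t\bA}W_0\|_{1/4}\,dt\lesssim\tau^{15/16}|W_0|_\XX$.
\end{proposition}

\begin{proof}
{\bf Step 1.} Growth of the weighted norm. Let $\bk$ be in the Schwartz class, with norm $1$ in $\mathbb T_{1/4}$. Let $U=e^{-t\bA}(\bk,0)$ and $W=SU$. Then $|W(0)|_\XX\lesssim1$ and $\dt W+\bA W=(\mathbf f,0)$, with $\mathbf f=\partial_\lambda\bG_\lambda[0]\bp$. By Lemmas \ref{Lvar} and \ref{LN}, \eqref{deep} and \eqref{vf},
\[
|\mathbf f|_2\lesssim\min\big(1,\ t^{-1}(\|JW\|_{1/4}+1)\big).
\]
Since $J$ is compact and $\bA$ has no eigenvalue, the RAGE theorem \cite[Theorem XI.115]{RS} applies. It gives, for every $\gamma>0$, some $\tau\ge1$ such that $\int_0^\tau\|Je^{-s\bA}W_0\|_{1/4}ds\le\gamma\tau|W_0|_\XX$ for all $W_0$. By Duhamel's formula, $\int_t^{t+\tau}\|JW\|_{1/4}\le\gamma\tau|W(t)|_\XX+C\tau^2$, and therefore
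\[
|W(t+\tau)|_\XX\le\Big(1+\frac{C\gamma\tau}t\Big)|W(t)|_\XX+\frac{C\tau^2}t ,
\]
with $C$ independent of $\gamma$. Taking $C\gamma=1/4$ and iterating, we get $|W(t)|_\XX\lesssim\jb t^{1/4}$.

\noindent{\bf Step 2.} Weak decay. Let $\bk_0$ have norm $1$ in $\mathbb T_{1/4}$. Truncate it smoothly to $|x|\le\rho$ and subtract a multiple of $\varsigma_\rho$, to obtain $\bk_1$ with $\jb{\bk_1,1}=0$. The multiple is $O(\rho^{1/4})$, so $|\bk_0-\bk_1|_2\lesssim\rho^{-1/4}$ and $\bk_1$ is bounded in $\mathbb T_0$. Now $\frac t2\bz=-\frac t2\dt\bp=-\bw+x\psi_x-\frac32\bp$. Integrating by parts and using \eqref{spaces}, we get for $t\ge4$
\[
|\jb{\bz(t),\bk_0}|\lesssim\rho^{-1/4}+t^{-3/4}\rho^{1/2}\log\rho .
\]
With $\rho=t^{1/2}$, this shows that $Je^{-t\bA}J^*=\cos(t\bG_0^{1/2})$ has norm $O(\jb t^{-1/8})$ from $\mathbb T_{1/4}$ to its dual. By the $TT^*$ argument and Schur's test, $\int_0^\tau\|Je^{-t\bA}W_0\|^2_{1/4}dt\lesssim\tau^{7/8}|W_0|^2_\XX$. We conclude by the Cauchy--Schwarz inequality.
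\end{proof}

\subsection{The nonlinear problem}\label{S43}

Here and in Section \ref{S5}, we consider a solution on $[0,T^*]$, with $T^*\ge2$, such that
\begin{equation}\label{boot}
|U|_{\XX^m}+\jb t^{1/2}\cA+\jb t^{-\delta}(\cN+|W|_\XX)\le\ep_1 .
\end{equation}
The parameters are chosen in the following order: $\kappa>0$ small depending on $m$, then $N$ large, then $\delta\le\kappa$ small, then $\ep_1$ small. We write $f\lessapprox g$ for $f\lesssim t^{C\kappa}g$, where the constant $C$ in the exponent depends only on $m$. In estimates that involve $T$ instead of $t$, the loss is $T^{C\kappa}$.

\begin{proposition}\label{Ploc}
For $t,T\in[1,T^*]$ and $1/2\le\alpha\le1$,
\[
|q|+|\dot q|\lesssim\ep_1t^{-1+2\delta},\qquad \fb_\alpha\lessapprox\ep_1t^{-2(1-\alpha)},\qquad \int_T^{T^*}\cL\,dt\lessapprox\ep_1T^{-1/64}.
\]
\end{proposition}

\begin{proof}
{\bf Step 1.} Pointwise decay. Since $\frac t2\zeta_t=\eta+\zeta-x\zeta_x$ and $H$ commutes with $x\dx$, we have $|\jb x^{-1}\zeta_t|_2+|\jb x^{-1}H\zeta_t|_2\lesssim\ep_1t^{-1+\delta}$. The real and imaginary parts of \eqref{heq} are
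\begin{equation}\label{parts}
\psi_x=-H\zeta_t+\re(\cK h+Z_xe(Z)),\qquad H\psi_x=\zeta_t+\im(\cK h+Z_xe(Z)).
\end{equation}
With \eqref{Kw} and \eqref{ebound}, they give $Y\lesssim\ep_1t^{-1+\delta}+\cA Y+[\phi]_{1/4}$. Lemma \ref{LN} and \eqref{vf} give $[\phi]_{1/2}\lesssim\ep_1t^{-1+\delta}+\cA Y$. Using also \eqref{flux}, we conclude that
\begin{equation}\label{crude}
Y+[\phi]_{1/2}+|\dot q|\lesssim\ep_1t^{-1+\delta}.
\end{equation}

To estimate $q$, test the identity $\frac t2\dt\bp=\bw+B\eta-x\psi_x+\frac32\bp$ against the triple $(-\varsigma_\rho,-\varsigma_\rho,\frac1{2\ell})$, which has zero mean. By \eqref{sys}, the left-hand side gives $\frac t2(-q+O(\ep_1\rho^{-1/2}+\cA^2))$. By \eqref{spaces}, the right-hand side gives $O(\ep_1t^\delta\log\rho)$. We take $\rho=2t^2$.

\noindent{\bf Step 2.} Integrated decay. Split $[T,2T]\subset[1,T^*]$ into intervals of length $\tau\sim T^{1/4}$. We have
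\[
Je^{-s\bA}(\mathbf f_1,\mathbf f_2)=\cos(s\bG_0^{1/2})\mathbf f_1+\bG_0^{1/2}\sin(s\bG_0^{1/2})\mathbf f_2 ,
\]
and $\mathbb T_{1/4}\subset H^1$. Thus $Je^{-s\bA}$ is uniformly bounded from $H^{-1}\times H^{-1/2}$ to the dual of $\mathbb T_{1/4}$. On each interval, Duhamel's formula, \eqref{Wlin} and Proposition \ref{PL} give
\[
\frac1\tau\int_t^{t+\tau}\|\be\|_{1/4}\lesssim\ep_1T^\delta(\tau^{-1/16}+\tau T^{-1/2})\lesssim\ep_1T^{\delta-1/64}.
\]
Moreover $|\jb x^{-1/4}\zeta|_2\lesssim|\zeta|_3\lesssim\ep_1t^{-1/6}$. Hence \eqref{vf} yields $\int_T^{2T}\|\dt\bz\|_{1/4}\lesssim\ep_1T^{\delta-1/64}$.

The operator $H$ is bounded on $L^2(\jb x^{1/2}dx)$ and commutes with $\dx$ and $x\dx$. By duality, $\jb x^{-2}\zeta_t$ and $\jb x^{-2}H\zeta_t$ are therefore $O(\|\dt\bz\|_{1/4})$ in $H^{-1}$. Since $\cA Y\lesssim\ep_1t^{-3/2+\delta}$, Lemma \ref{LN}, \eqref{parts} and \eqref{Kw} give
\begin{equation}\label{fine}
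\int_T^{2T}\big([\phi]_{1/4}+|\jb x^{-2}h|_{H^{-1}}\big)dt\lesssim\ep_1T^{\delta-1/64}.
\end{equation}

\noindent{\bf Step 3.} Derivatives. Fix an integer $M\ge1/\kappa$. Differentiating \eqref{sys} in time, and using the tame estimates and the interior estimates on $K$, we get
\[
\sum_{j\le M}\big(|\dt^jh|_{H^M}+[\dt^j\phi]_1\big)\lesssim\cN(1+\cN)^{C_M}\lesssim\ep_1t^\kappa ,
\]
provided that $N$ is large and then $\delta$ small. For functions with values in a Banach space, one has $\|f^{(j)}\|_{L^p}\lesssim\|f\|_{L^p}^{1-j/M}\|f\|_{W^{M,p}}^{j/M}$ on $[T,2T]$, uniformly in $T\ge1$. We apply this to \eqref{crude} with $p=\infty$ and to \eqref{fine} with $p=1$, and then interpolate between $H^{-1}$ and $H^M$. This gives $\fb_{1/2}\lessapprox\ep_1t^{-1}$ and $\int_T^{2T}\cL\lessapprox\ep_1T^{-1/64}$. It remains to interpolate between $\fb_{1/2}$ and $\fb_1$, and to sum over dyadic intervals.
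\end{proof}

\section{The outgoing waves}\label{S5}

We work on one side of the object, for $t\ge1$. The quadratic terms are removed in \S\ref{S51}, and the asymptotic equation is derived in \S\ref{S52}. It is the same as the one found in \cite{IP,AD,IT} without object. We only need it in a weak norm, which shortens its derivation.

\subsection{Normal form and stationary phase}\label{S51}

For $N$ large, the frequencies $|\xi|\ge t^\kappa$ contribute $O(\ep_1t^{-2})$ to $|u|_{H^{m+6}}$. Hence \eqref{boot} implies
\begin{equation}\label{Lp}
|u|_{W^{m+5,p}}\lessapprox\ep_1t^{-1/2+1/p},\qquad 2\le p\le\infty .
\end{equation}
The effect of the object is contained in $R_e=-\im(Z_xe(Z))$. By \eqref{ebound} with $\alpha=\frac12+\kappa$ and $\alpha=\frac14$, and by Proposition \ref{Ploc},
\begin{equation}\label{Re}
|R_e|_{H^{10}}\lessapprox\ep_1t^{-1},\qquad |\dx R_e|_2\lesssim\cL .
\end{equation}
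We have $\cK_1=\dx[\zeta,H]$ and $\cK_2=\frac i2\dx[\zeta,[\zeta,|D|]]$. Iterating \eqref{heq} and using \eqref{Kn}, we find
\[
\zeta_t=|D|\psi+G_2+G_3+R_e,\qquad \psi_t=-\zeta+Q_2+Q_3,
\]
up to errors that are $\lessapprox\ep_1t^{-3/2}$ in $H^9$. Here
\begin{align*}
G_2&=\cK_1|D|\psi,& G_3&=\cK_1G_2-\tfrac12\dx[\zeta,[\zeta,|D|]]\psi_x,\\
Q_2&=\tfrac12\big((|D|\psi)^2-\psi_x^2\big),& Q_3&=|D|\psi\,(G_2+\zeta_x\psi_x).
\end{align*}
We use the classical normal form (see \cite{CHSW})
\[
\tilde u=u+\tfrac12|D|(H\zeta)^2+i|D|^{1/2}H(H\zeta\,|D|\psi).
\]
The quadratic terms cancel by the identity $H(fHg+gHf)=Hf\,Hg-fg$, applied to $(\zeta,\psi_x)$ and to $(\psi_x,\psi_x)$. Since $|H\zeta|_{W^{9,\infty}}\lesssim|\zeta|_{W^{10,6}}\lessapprox\ep_1t^{-1/3}$, we obtain
\begin{equation}\label{nf}
\dt\tilde u+i|D|^{1/2}\tilde u=C_1+i|D|^{1/2}C_2+R_e+O_{L^2}(\ep_1t^{-5/4}),
\end{equation}
with
\[
C_1=G_3+|D|(H\zeta\,HG_2),\qquad C_2=Q_3+H(HG_2\,|D|\psi+H\zeta\,|D|Q_2).
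\]
These expressions are trilinear in $(\zeta,\psi_x)$, and bounded from $W^{3,6}$ to $L^2$ and to $H^1$ respectively. Define the profile $g(t,\xi)=e^{it|\xi|^{1/2}}\hat{\tilde u}(t,\xi)$, and set
\[
\varphi=-\frac{t^2}{4|x|},\qquad \xi_*=\varphi_x=\frac{t^2\sgn x}{4x^2},\qquad (\cM_tf)(x)=e^{i\pi/4}\sqrt{\frac2{\pi t}}\,|\xi_*|^{3/4}f(\xi_*)e^{i\varphi}.
\]
The operator $\sqrt{2\pi}\cM_t$ is unitary on $L^2(\R)$.

\begin{lemma}\label{Lprof}
One has
\begin{equation}\label{gb}
|\jb\xi^{N-2}g|_2+|\jb\xi^{-2}\xi\partial_\xi g|_2+\big||\xi|^{1/2}\jb\xi^{N/2-2}g\big|_\infty\lessapprox\ep_1 .
\end{equation}
If $\mathfrak p(\xi)=|\xi|^s$ or $|\xi|^s\sgn\xi$, with $0\le s\le20$, then
\begin{equation}\label{asy}
|\mathfrak p(D)u-\cM_t(\mathfrak pg)|_\infty\lessapprox\ep_1t^{-3/4}.
\end{equation}
\end{lemma}

\begin{proof}
The first term in \eqref{gb} is $O(\cN)$. For the second, we use
\[
\xi\partial_\xi g=\tfrac t2\dt g-g-e^{it|\xi|^{1/2}}\widehat{S_0\tilde u}.
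\]
By \eqref{nf}, \eqref{Lp} and \eqref{Re}, $|\dt g|_2\lessapprox\ep_1t^{-1}$. Since $S_0\zeta=\eta+\zeta$ and $S_0\psi=w+B\eta+\frac32\psi$, Leibniz' rule gives $|S_0\tilde u|_{H^{-2}}\lesssim\ep_1t^\delta$. The third term is bounded by interpolation between the first two on dyadic intervals.

Let $\mathcal U_tf$ be the inverse Fourier transform of $e^{-it|\xi|^{1/2}}f$. If $f$ is supported in $|\xi|\sim\lambda$, then
\begin{equation}\label{sp}
|\mathcal U_tf-\cM_tf|_\infty\lesssim t^{-3/4}\lambda^{1/8}(|f|_2+\lambda|f'|_2).
\end{equation}
Indeed, by scaling we may take $\lambda=1$, and the case $t\le1$ is then trivial. Away from the stationary point, one integrates by parts. Near it, a change of variables makes the phase quadratic, and one uses Plancherel's formula and $|e^{iy^2/4t}-1|\lesssim\min(1,y^2/t)$.

We sum \eqref{sp} over $\lambda\le t^\kappa$; higher frequencies are negligible by \eqref{gb}. This proves \eqref{asy} for $\tilde u$. Finally, $|u-\tilde u|_{W^{22,4}}\lessapprox\ep_1t^{-3/4}$ by \eqref{Lp} with $p=8$.
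\end{proof}

\subsection{The asymptotic equation}\label{S52}

Let
\[
\Theta(t,\xi)=\frac{\xi^4}\pi\int_1^t|g(s,\xi)|^2\frac{ds}s,\qquad \|f\|_Z=\sup_\xi|\xi|^{3/4}\jb\xi^m|f(\xi)| .
\]

\begin{proposition}\label{PZ}
There is $c>0$ such that $\|(e^{i\Theta}g)(t)-(e^{i\Theta}g)(T)\|_Z\lesssim\ep_1T^{-c}$ for $1\le T\le t\le T^*$.
\end{proposition}

\begin{proof}
It suffices to consider $t\in[T,2T]$. We use two more parameters, with $\kappa\ll\gamma'\ll\gamma\ll1$, chosen from right to left.

\noindent{\bf Step 1.} Reduction to plane waves. Let $g^\flat$ be obtained by mollifying $g$ at scale $t^{-\gamma}$ in the variable $\log|\xi|$, and truncating smoothly to $t^{-\gamma}\lesssim|\xi|\lesssim t^\gamma$. By \eqref{gb},
\[
|\xi|^{3/4}\jb\xi^4|g-g^\flat|\lessapprox\ep_1t^{-\gamma/4}.
\]
The function $u^\flat=\cM_tg^\flat$ has the form $be^{i\varphi}$, where $b$ is supported in $t^{1-\gamma}\lesssim|x|\lesssim t^{1+\gamma}$, and each derivative of $b$ gains a factor $t^{-1+C\gamma}$. Interpolating between \eqref{asy} and the $L^2$ bounds, we get
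\[
\big|(\zeta,\psi_x)-(1,|\xi_*|^{1/2}\sgn\xi_*)\re u^\flat\big|_{W^{3,6}}\lessapprox\ep_1t^{-1/3-\gamma/6}.
\]
We may thus substitute these approximations in $C_1$ and $C_2$, with an error $\lessapprox\ep_1t^{-1-\gamma/6}$ in $L^2$.

On a term $be^{ij\varphi}$ of the above type, $\dx$ acts as multiplication by $ij\xi_*$, up to a term smaller by a factor $t^{-1+C\gamma}$. If $j\neq0$, then $H$ acts as multiplication by $-i\sgn(j\xi_*)$, up to an error $O(t^{-\infty})$, by non-stationary phase. The case $j=0$ only occurs in quadratic expressions. In $C_1$ and $C_2$, whenever $H$ acts on a quadratic expression it comes with a derivative, so these terms also gain a factor $t^{-1+C\gamma}$.

It is therefore enough to compute $C_1$ and $C_2$ on a plane wave $\zeta=\varrho\cos\vartheta$, $\psi=|\xi|^{-1/2}\varrho\sin\vartheta$, with $\vartheta_x=\xi$. One finds $G_2=0$ and $Q_2=-\frac12|\xi|\varrho^2\cos2\vartheta$, and then
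\[
C_1=\tfrac14|\xi|^{5/2}\varrho^3\sin\vartheta,\qquad C_2=\tfrac34\xi^2\varrho^3(\cos3\vartheta-\cos\vartheta).
\]
These formulas hold with $\xi=\xi_*$ and $\varrho e^{i\vartheta}=u^\flat$, up to errors $\lessapprox\ep_1t^{-1-\gamma/6}$ in $L^2$.

\noindent{\bf Step 2.} The equation in $H^{-1}$. Let $I=\{T^{-\gamma'}<|\xi|<2T^{\gamma'}\}$ and $f\in H^1_0(I)$. We test \eqref{nf} against $\mathcal U_tf$, moving $|D|^{1/2}$ onto the test function. By \eqref{Re}, the contribution of $R_e$ is $O(T^{\gamma'}\cL|f|_2)$.

The main terms of $C_1$ and $C_2$ are $\lessapprox\ep_1t^{-1/2}$ in $L^1$. By \eqref{sp}, we may replace $\mathcal U_t$ by $\cM_t$ in their contribution, with an error $O(\ep_1t^{-5/4+C\gamma'}|f|_{H^1})$. The terms in $e^{ij\vartheta}$ with $j\ne1$ then contribute $O(\ep_1t^{-2+C\gamma}|f|_{H^1})$, after one integration by parts in $x$. The remaining term is
\[
\Big(\frac1{8i}-\frac{3i}8\Big)|\xi_*|^{5/2}|u^\flat|^2u^\flat=\cM_t\Big(-\frac{i\xi^4}{\pi t}|g^\flat|^2g^\flat\Big).
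\]
We finally replace $g^\flat$ by $g$ on $I$. With Proposition \ref{Ploc}, and since $\gamma/6<1/64$, we obtain
\begin{equation}\label{ode}
\int_T^t\Big|\partial_sg+\frac{i\xi^4}{\pi s}|g|^2g\Big|_{H^{-1}(I)}ds\lesssim\ep_1T^{-\gamma/6+C\gamma'} .
\end{equation}

\noindent{\bf Step 3.} Interpolation. By \eqref{gb}, $g/\ep_1$ and $\Theta(t)-\Theta(T)$ are $O(T^{C\gamma'})$ in $H^1(I)$. The function
\[
d=e^{i(\Theta(t)-\Theta(T))}g(t)-g(T)
\]
is therefore $O(\ep_1T^{C\gamma'})$ in $H^1(I)$. By \eqref{ode}, it is $O(\ep_1T^{-\gamma/6+C\gamma'})$ in $H^{-1}(I)$. Since $|d|_\infty\lesssim|d|_{H^{-1}}^{1/4}|d|_{H^1}^{3/4}$ on $I$, we get $|\xi|^{3/4}\jb\xi^m|d|\lesssim\ep_1T^{-\gamma/24+C\gamma'}$ there. Outside $I$, \eqref{gb} gives $|\xi|^{3/4}\jb\xi^m|g|\lessapprox\ep_1T^{-\gamma'/4}$. The result follows with $c=\gamma'/8$.
\end{proof}

\section{Main result}\label{S6}

Recall that $u^\pm=\zeta^\pm+i|D|^{1/2}\psi^\pm$. The condition $U^{\rm in}\in\XX^\infty$ contains the compatibility conditions at the walls: the odd derivatives of $\zeta^{\rm in}$ and $\psi^{\rm in}$ vanish at the contact points. The regularity assumptions below hold whenever $\zeta^\pm$ and $\psi^\pm$ are initially even Schwartz functions.

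\begin{theorem}\label{main}
Let Assumption \ref{ass} be satisfied, the object being fixed or heaving.

\noindent{\bf i.} Assume that there is no trapped mode. Then there are $N\in\mathbb N$ and $c>0$ such that, for every $\delta>0$, there are $\ep_0,C>0$ with the following property. If $U^{\rm in}$ and $x\dx U^{\rm in}$ belong to $\XX^\infty$ and
\[
\ep:=|U^{\rm in}|_{\XX^{N+5}}+|x\dx U^{\rm in}|_{\XX^1}\le\ep_0,
\]
then the floating body problem \eqref{sys} has a unique solution $U\in C^\infty([0,\infty);\XX^\infty)$ with data $U^{\rm in}$. It satisfies $|U(t)|_{\XX^N}\le C\ep\jb t^\delta$, $\int_0^\infty|\dot q|\,dt\le C\ep$, and
\begin{equation}\label{decay}
|u^\pm(t)|_{W^{20,\infty}}\le C\ep\jb t^{-1/2},\qquad |q(t)|+|\dot q(t)|\le C\ep\jb t^{-1+\delta}.
\end{equation}
Moreover, there are continuous functions $\alpha^\pm$, bounded by $C\ep$, such that, uniformly in $x\ne0$ and $t\ge1$,
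\[
u^\pm(t,x)=\frac{\alpha^\pm(x/t)}{\sqrt t}\exp\Big(-\frac{it^2}{4|x|}-\frac i{64}\frac{|\alpha^\pm(x/t)|^2}{|x/t|^5}\log t\Big)+O(\ep t^{-1/2-c}).
\]

\noindent{\bf ii.} Conversely, if all such small data generate global solutions satisfying \eqref{decay}, for some $N$, $C$ and $\delta<1$, then there is no trapped mode.
\end{theorem}

\begin{proof}
{\bf Step 1.} Improvement of the low norms. We may assume that $\delta$ is small. Let $\ep_1=\Lambda\ep$, with $\Lambda$ large and $\Lambda^2\ep\le1$. By \eqref{Gsm}, $\cN(0)+|W(0)|_\XX\lesssim\ep$, so \eqref{boot} holds initially. Assume that it holds on $[0,T^*]$, and let $T_0\ge2$. The constants below do not depend on $\Lambda$, $T_0$ or $T^*$.

Conservation of energy gives $|U|_\XX\lesssim\ep$, and hence $|g|_2\lesssim\ep+\ep_1^2\lesssim\ep$. For $t\le T_0$, we interpolate these bounds with \eqref{boot} and, if $T^*\ge T_0$, with \eqref{gb}. Using \eqref{low}, we find
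\[
|U|_{\XX^m}+\cA+\cL\lesssim\Lambda^{-1/2}T_0\ep_1,\qquad \|g(T_0)\|_Z\lesssim\Lambda^{-1/4}T_0\ep_1 .
\]
For $t\ge T_0$, Proposition \ref{PZ} gives $\|g(t)\|_Z\le\|g(T_0)\|_Z+C\ep_1T_0^{-c}$. By \eqref{asy}, \eqref{Lp} and Proposition \ref{Ploc},
\[
|U|_{\XX^m}+t^{1/2}\cA\lesssim\ep+\|g(t)\|_Z+\ep_1t^{-c},\qquad \int_{T_0}^t\cL\lesssim\ep_1T_0^{-c}.
\]
With $\iota=\Lambda^{-1/4}T_0^2+T_0^{-c}$, we therefore have on $[0,T^*]$
\begin{equation}\label{imp}
|U|_{\XX^m}+\jb t^{1/2}\cA+\int_0^t\cL\lesssim\iota\ep_1 .
\end{equation}

\noindent{\bf Step 2.} Improvement of the high norms. By Propositions \ref{PN} and \ref{PW}, $y=(E_N+E_S)^{1/2}$ satisfies $y'\le C(\cA^2+\cL)(1+y)$. Hence
\[
1+y(t)\le(1+C\ep)\exp\big(C\iota\ep_1+C\ep_1^2\log(1+t)\big).
\]
If $\ep_1^2\ll\delta$, this gives $\cN+|W|_\XX\lesssim(\Lambda^{-1}+\iota+\delta^{-1}\ep_1)\ep_1\jb t^\delta$.

Choose $T_0$ large, then $\Lambda$ large, then $\ep_0$ small. Together with \eqref{imp}, this proves \eqref{boot} with $\ep_1/2$ in place of $\ep_1$. In particular $|U|_{\XX^m}\le\ep_*$, so Proposition \ref{LWP} extends the solution by one unit of time. By continuity, the solution is global and \eqref{boot} holds for all times. The bounds on $q$ follow from Proposition \ref{Ploc}, after renaming $\delta$, and from $|\dot q|\lesssim\cL$.

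\noindent{\bf Step 3.} Asymptotics. By Proposition \ref{PZ}, $e^{i\Theta}g=g_\infty+O(\ep t^{-c})$ in the norm $\|\cdot\|_Z$, for some $g_\infty$. Consequently,
\[
\Theta=\frac{\xi^4}\pi|g_\infty|^2\log t+\Theta_\infty(\xi)+O(t^{-c})
\]
uniformly in $\xi$. We insert this in \eqref{asy} and set $\alpha=e^{i\pi/4}\sqrt{2/\pi}\,|\xi_*|^{3/4}(e^{-i\Theta_\infty}g_\infty)(\xi_*)$. The formula follows, because $\frac1\pi\xi_*^4|g_\infty|^2=\frac12|\xi_*|^{5/2}|\alpha|^2$ and $|\xi_*|^{1/2}=t/(2|x|)$.

\noindent{\bf Step 4.} The converse. Let $\bk$ be in the Schwartz class and take $U^{\rm in}=s(\bk,0)$. Proposition \ref{LWP} requires no spectral assumption, and shows that $s^{-1}\bz(t)\to\cos(t\bG_0^{1/2})\bk$ as $s\to0$, for each $t$. By \eqref{decay}, this limit tends to zero uniformly as $t\to\infty$, and hence weakly in $L^2$. An eigenfunction of $\bG_0$ would thus be orthogonal to every such $\bk$, which is impossible.
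\end{proof}

Combining the theorem with Proposition \ref{PJ} gives an unconditional statement.

\begin{corollary}\label{cor}
Let Assumption \ref{ass} be satisfied and assume that $\cB\subset\{|x|\le\ell\}$. Then the conclusions of Theorem \ref{main}\,{\bf i} hold. In particular, if the object is released from rest in still water with a small vertical displacement $q_0$, then \eqref{E1}--\eqref{E2} has a global smooth solution, and $|q(t)|+|\dot q(t)|\le C|q_0|\jb t^{-1+\delta}$.
\end{corollary}

\end{document}
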